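\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Cons}[equation]{Construction}
\newtheorem{Rec}[equation]{Recollection}
\newtheorem{Exa}[equation]{Example}

\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\coker}{coker}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
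\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\unit}{\mathbf{1}}

\begin{document}

\title{Thick tensor ideals in equivariant complex bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the thick tensor ideals of compact modules over the equivariant complex bordism spectrum $\MU_A$, for every abelian compact Lie group $A$. The Balmer spectrum of this category is the homogeneous Zariski spectrum of the $A$-equivariant Lazard ring.

This ring is not Noetherian, and the main step is a Nakayama lemma for even ring spectra which needs no finiteness hypothesis on their coefficients. We prove it by realizing valuations of the coefficient ring as modules, using spherical Witt vectors.
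\end{abstract}

\subjclass[2020]{18F99, 55N22, 55P43, 55P91}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The theorem of Hopkins, Neeman, and Thomason \cite{Hop87,Nee92,Tho97} recovers the Zariski spectrum of a commutative ring $\Lambda$ from its perfect complexes:
\begin{equation}\label{eq:thomason}\tag{$\ast$}
\Spc(\Perf(\Lambda))\cong\Spec(\Lambda).
\end{equation}
In Thomason's form it holds for every $\Lambda$. For ring spectra, equivariant or not, \eqref{eq:thomason} is replaced by Balmer's comparison map $\rho$ to the homogeneous spectrum of the coefficient ring \cite{Bal10}, and $\rho$ need not be a homeomorphism. It is one for equivariant $K$-theory and for Borel-equivariant Lubin--Tate theory of finite groups \cite{BCHNP}. The proofs use that the coefficients are Noetherian.

This leaves open the case of the universal complex oriented theory, tom Dieck's equivariant complex bordism $\MU_A$ for an abelian compact Lie group $A$. By a theorem of Hausmann \cite{Hau22}, its coefficient ring $L_A=\pi_*^A\MU_A$ is the equivariant Lazard ring, which classifies $A$-equivariant formal group laws. Two difficulties arise:
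\begin{enumerate}
\item The ring $L_A$ is not Noetherian and has infinite Krull dimension. Even a bijective comparison map is therefore not a homeomorphism for formal reasons.
\item The homotopy groups of a compact module are not known to be finitely generated over $L_A$, so Nakayama's lemma cannot be applied to them.
\end{enumerate}
We overcome both, and obtain the analogue of \eqref{eq:thomason}:

\begin{Thm*}[Informal version]
Thick tensor ideals of compact $\MU_A$-modules are classified by the Zariski spectrum of the equivariant Lazard ring.
\end{Thm*}

\subsection*{Main results}

Write $\Perf_A(\MU_A)$ for the category of compact $\MU_A$-modules in genuine $A$-spectra, and $\Phi^B$ for geometric fixed points at a closed subgroup $B$.

\begin{thmx}[Theorem~\ref{thm:main} and Corollary~\ref{cor:classification}]\label{thmx:bordism}
For every abelian compact Lie group $A$, the comparison map is a homeomorphism
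\[
\rho\colon\Spc(\Perf_A(\MU_A))\xrightarrow{\ \cong\ }\Spec^h(L_A).
\]
In particular, there is a bijection
\[
\begin{Bmatrix}\text{Thick $\otimes$-ideals of}\\ \Perf_A(\MU_A)\end{Bmatrix}
\xrightarrow{\ \sim\ }
\begin{Bmatrix}\text{Thomason subsets}\\ \text{of }\Spec^h(L_A)\end{Bmatrix},
\]
and every compact module generates the same thick $\otimes$-ideal as a Koszul object on finitely many homogeneous elements of $L_A$.
\end{thmx}

The proof rests on a non-equivariant theorem. Call an even commutative ring spectrum $R$ \emph{residually polynomial} if each homogeneous localization $(R_*)_\fp$ becomes a localization of a polynomial ring $\Z[s_1,s_2,\dots]$ after dividing by a finite regular sequence (Definition~\ref{def:respoly}). The geometric fixed points $\Phi^B\MU_A$ are residually polynomial. So is the fixed point spectrum $(\MU_T)^T$ of a torus $T$, where the regular sequences consist of Euler classes.

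\begin{thmx}[Theorem~\ref{thm:even}]\label{thmx:even}
If $R$ is residually polynomial, then the comparison map $\Spc(\Perf(R))\to\Spec^h(R_*)$ is a homeomorphism.
\end{thmx}

Evenness alone does not suffice, see Example~\ref{ex:quasiaffine}.

We outline the argument. Residue fields show that $\rho$ is bijective, so the issue is to prove that the support of a perfect module $M$ is closed under Zariski specialization. This can be tested on valuations of rank one. For each such valuation we build an $R$-module $N$ whose homotopy groups are the valuation ring. Valuation rings are coherent, so $\pi_*(M\otimes_RN)$ is finitely generated although $\pi_*M$ need not be. Nakayama's lemma then applies to $M\otimes_RN$. The existence of $N$ is the technical core of the paper:

\begin{thmx}[Theorem~\ref{thm:realization}]\label{thmx:realization}
Let $R$ be residually polynomial, and let $\varphi\colon R_*\to V$ be a ring homomorphism to the valuation ring of a complete, algebraically closed, non-archimedean field. Then there is an $R$-module $N$ with $\pi_*N\cong V[u^{\pm1}]$, on which $a\in R_{2d}$ acts as $\varphi(a)u^d$.
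\end{thmx}

For a nonabelian finite group we determine the points of the spectrum and the topology of each stratum (Corollary~\ref{cor:nonabelian}). We do not determine how these strata are glued, and that problem remains open. We also do not classify localizing ideals; Example~\ref{ex:localizing} shows that residue fields cannot do so.

\subsection*{Relation to previous work}

Mathew \cite{Mat15} and Dell'Ambrogio--Stanley \cite{DS16} classify thick subcategories for even ring spectra with regular Noetherian coefficients. Our use of residue fields follows their arguments, which go back to Hopkins--Smith \cite{HS98}. Theorem~\ref{thmx:even} is a non-Noetherian counterpart of these results.

To prove that the equivariant comparison map is bijective, we compare the two decompositions indexed by subgroups, as Barthel--Castellana--Heard--Naumann--Pol do for Lubin--Tate theory \cite[Section 7]{BCHNP}; see also \cite{BCHS}. They pass from a bijection to a homeomorphism by a Noetherian criterion of Lau \cite[Corollary 2.8]{Lau23}. Theorem~\ref{thmx:realization} takes the place of that criterion here.

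The Balmer spectrum of finite $A$-spectra was computed by Barthel--Greenlees--Hausmann \cite{BGH20}, and Hausmann--Meier \cite{HM23} identified it with the space of \emph{invariant} primes of $L_A$. For arbitrary finite groups, see Burklund--Hausmann--Levy--Meier \cite{BHLM}. These results concern modules over the sphere. Theorem~\ref{thmx:bordism} concerns all compact $\MU_A$-modules and all homogeneous primes. To our knowledge it is new for every nontrivial $A$.

Finally, the reduction to valuations of rank one is familiar from the arc-topology of Bhatt--Mathew \cite{BM21}. Spherical Witt vectors are due to Lurie \cite{Lur18}, and they are used to construct points of ring spectra in \cite{BSY22}.

\subsection*{Outline of the document}

Section~\ref{sec:prelim} collects the tensor-triangular geometry that we need. Section~\ref{sec:fields} constructs residue fields. Section~\ref{sec:nakayama} proves Theorems~\ref{thmx:realization} and~\ref{thmx:even}, and Section~\ref{sec:bordism} deduces Theorem~\ref{thmx:bordism}. Section~\ref{sec:further} treats nonabelian groups and gives two examples.

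\subsection*{Notations and conventions}

A commutative ring spectrum is an $\mathbb{E}_\infty$-ring; equivariantly, no norms are required. It is \emph{even} if its odd homotopy groups vanish. We write $\bD$ for the duality functor. For an evenly graded commutative ring $\Lambda$, the space $\Spec^h(\Lambda)$ consists of the homogeneous prime ideals, and $\Lambda_\fp$ is obtained by inverting the homogeneous elements outside $\fp$. A \emph{graded field} is a nonzero graded ring in which every nonzero homogeneous element is invertible. Subgroups are closed.

\section{Tensor-triangular preliminaries}\label{sec:prelim}

In this section we recall the comparison map and record what follows formally once it is known to be bijective. Throughout, $\cK$ is an essentially small rigid tensor-triangulated category whose unit $\unit$ has an evenly graded endomorphism ring $\Lambda$.

\begin{Rec}\label{rec:balmer}
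The points of $\Spc(\cK)$ are the prime $\otimes$-ideals $\cP$. The sets $\supp(M)=\{\cP\mid M\notin\cP\}$ are constructible and form a basis of closed subsets. Support gives a bijection from thick $\otimes$-ideals to Thomason subsets, that is, unions of closed sets with quasi-compact complement \cite{Bal05}.

For homogeneous $f\in\Lambda$, let $\unit/f$ be its cone. The comparison map
\[
\rho\colon\Spc(\cK)\to\Spec^h(\Lambda)
\]
of \cite[Section 5]{Bal10} is natural in $\cK$ and is characterized by $\rho^{-1}(V(f))=\supp(\unit/f)$. Both spaces are spectral. For a finite sequence $f=(f_1,\dots,f_n)$ of homogeneous elements we put $\Kos(f)=\unit/f_1\otimes\dots\otimes\unit/f_n$.
\end{Rec}

\begin{Lem}\label{lem:bijective}
Suppose that $\rho$ is bijective.
\begin{enumerate}
\item[(a)] For every $M\in\cK$, the set $\rho(\supp M)$ is constructible. If all these sets are closed under specialization, then $\rho$ is a homeomorphism.
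\item[(b)] Let $\fp=\rho(\cP)$. Then $M\in\cP$ if and only if there are a finite sequence $f$ of homogeneous elements of $\fp$ and a homogeneous $\sigma\notin\fp$ which acts as zero on $M\otimes\Kos(f)$.
\end{enumerate}
\end{Lem}

\begin{proof}
The map $\rho$ is a continuous bijection for the constructible topologies. These are compact Hausdorff, so $\rho$ preserves constructible sets. A constructible set which is closed under specialization is closed. Since supports form a basis of closed sets, (a) follows.

For (b), suppose that $\sigma$ acts as zero on $M\otimes\Kos(f)$. This object is then a retract of $M\otimes\Kos(f)\otimes\unit/\sigma$, which lies in $\cP$. No $\unit/f_i$ lies in $\cP$, so $M\in\cP$.

Conversely, let $M\in\cP$. By injectivity of $\rho$, the point $\cP$ is the intersection of the constructible sets $\supp(\Kos(f))\setminus\supp(\unit/\sigma)$, with $f$ in $\fp$ and $\sigma\notin\fp$. This family is closed under finite intersections. By compactness, one of its members is disjoint from $\supp(M)$. Thus $M\otimes\Kos(f)$ lies in the thick $\otimes$-ideal generated by $\unit/\sigma$, and a power of $\sigma$ acts as zero on it.
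\end{proof}

\begin{Rec}\label{rec:surjective}
A jointly conservative family of coproduct-preserving tensor-triangulated functors between rigidly-compactly generated categories induces a jointly surjective family of maps on the Balmer spectra of compact objects \cite{BCHS}.
\end{Rec}

\section{Residue fields for even ring spectra}\label{sec:fields}

In this section we show that the comparison map of a residually polynomial ring spectrum $R$ is bijective. Unadorned tensor products of $R$-modules are taken over $R$.

\begin{Def}\label{def:respoly}
An even commutative ring spectrum $R$ is \emph{residually polynomial} if, for every $\fp\in\Spec^h(R_*)$, there are a finite regular sequence $x_1,\dots,x_r$ of homogeneous elements of $\fp(R_*)_\fp$ and an isomorphism of graded rings
\begin{equation}\label{eq:chart}
(R_*)_\fp/(x_1,\dots,x_r)\cong\Z[s_1,s_2,\dots]_{\fp_0}.
\end{equation}
Here the $s_i$ form an at most countable set of homogeneous variables, and $\fp_0$ is a homogeneous prime.
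\end{Def}

\begin{Lem}\label{lem:regularsequence}
If $R$ is residually polynomial, then $\fp(R_*)_\fp$ is generated by an at most countable regular sequence of homogeneous elements.
\end{Lem}

\begin{proof}
It suffices to treat the right side of \eqref{eq:chart}. Let $P_n$ be the homogeneous localization of $\Z[s_1,\dots,s_n]$ at the contraction of $\fp_0$, with maximal homogeneous ideal $\fm_n$. Then $P_0$ is $\Q$ or some $\Z_{(p)}$. The map $P_n\to P_{n+1}$ is flat, and $P_{n+1}/\fm_nP_{n+1}$ is a localization of a polynomial ring in one variable over the graded field $P_n/\fm_n$. Its maximal homogeneous ideal is therefore zero or generated by one non-zero-divisor. So a regular sequence generating $\fm_n$ extends to one generating $\fm_{n+1}$. By flatness, the union of these sequences is regular in $\colim P_n$.
\end{proof}

\begin{Cons}\label{con:fields}
Fix such a sequence $f_1,f_2,\dots$ for $\fp$. After clearing denominators we may assume that $f_i\in R_*$. Put
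\[
K_n(\fp)=R_\fp\otimes\Kos(f_1,\dots,f_n)\qquad\text{and}\qquad K(\fp)=\colim_nK_n(\fp).
\]
Then $\pi_*K_n(\fp)=(R_*)_\fp/(f_1,\dots,f_n)$, and $\pi_*K(\fp)$ is the graded residue field at $\fp$.

The quotient of an even $\mathbb{E}_2$-ring by any sequence of even elements admits the structure of an $\mathbb{E}_1$-algebra \cite{HW18}; see also \cite{Ang08}. Hence $K_n(\fp)$ and $K(\fp)$ are $\mathbb{E}_1$-algebras over $R$. Their homotopy modules are cyclic, so the unit differs from the inclusion $\eta$ of the bottom cell by a unit of $(R_*)_\fp$. We rescale so that $\eta$ is the unit. Every left $K(\fp)$-module is a sum of shifts of $K(\fp)$.
\end{Cons}

\begin{Prop}\label{prop:dichotomy}
Let $M\in\Perf(R)$ and $\fp\in\Spec^h(R_*)$.
\begin{enumerate}
\item[(a)] If $M\otimes K(\fp)=0$, then $M\otimes K_n(\fp)=0$ for some $n$.
\item[(b)] If $M\otimes K(\fp)\neq0$, then $K_n(\fp)$ is a retract of $M\otimes\bD M\otimes K_n(\fp)$ for some $n$.
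\end{enumerate}
\end{Prop}

\begin{proof}
We omit $\fp$ from the notation. In case (a), compactness shows that $M\otimes\eta\colon M\to M\otimes K_n$ is null for some $n$. The identity of $M\otimes K_n$ factors as
\[
M\otimes K_n\xrightarrow{M\otimes\eta\otimes K_n}M\otimes K_n\otimes K_n\longrightarrow M\otimes K_n,
\]
so it is null as well.

In case (b), let $F$ be the fiber of the coevaluation $R\to E=M\otimes\bD M$. The map of $K$-modules $K\to K\otimes E$ is nonzero, since it becomes split injective after tensoring with $M$. As $\pi_*K$ is a graded field, this map is itself split injective. Hence $K\otimes F\to K$ is null, and so is $F\to R\to K$. Since $F$ is compact, $F\to R\to K_n$ is null for some $n$. Thus $\eta\colon R\to K_n$ factors through $E$. Tensoring with $K_n$ and multiplying, we factor the identity of $K_n$ through $E\otimes K_n$.
\end{proof}

\begin{Cor}\label{cor:bijection}
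If $R$ is residually polynomial, then $\rho\colon\Spc(\Perf(R))\to\Spec^h(R_*)$ is bijective. Its inverse sends $\fp$ to $\cP(\fp)=\{M\mid M\otimes K(\fp)=0\}$.
\end{Cor}

\begin{proof}
Since $K(\fp)\otimes M$ is a sum of shifts of $K(\fp)$, the ideal $\cP(\fp)$ is prime. It contains $R/f$ exactly when $f\notin\fp$, so it maps to $\fp$.

Now let $\cP$ be any prime with $\rho(\cP)=\fp$. By \cite[Theorem 5.4]{Bal10}, it is the preimage of a prime $\cP'$ of $\Perf(R_\fp)$ lying over the maximal homogeneous ideal. Each $K_n(\fp)$ is a tensor product of cones of elements of that ideal, so $K_n(\fp)\notin\cP'$. Part (a) of Proposition~\ref{prop:dichotomy} now gives $\cP(\fp)\subseteq\cP$, and part (b) gives $\cP\subseteq\cP(\fp)$.
\end{proof}

\section{A Nakayama lemma via valuation rings}\label{sec:nakayama}

The goal of this section is to determine the topology on $\Spc(\Perf(R))$. We first realize valuations by modules, then prove a finiteness property of these modules, and finally deduce Theorem~\ref{thmx:even}.

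\subsection{Realizing valuations}

\begin{Not}\label{not:valuation}
Let $R$ be residually polynomial. Let $C$ be an algebraically closed field which is complete for a nontrivial valuation of rank one, and let $V$ be its valuation ring, with maximal ideal $\fm$. Fix a homomorphism of ungraded rings $\varphi\colon R_*\to V$. We let $\fq\subseteq\fp$ be the homogeneous primes generated by the homogeneous elements of $\ker(\varphi)$ and of $\varphi^{-1}(\fm)$, respectively. Note that $\varphi$ extends to $(R_*)_\fp$.
\end{Not}

\begin{Rec}\label{rec:witt}
There are a commutative ring spectrum $\bW$ and a surjection $\theta\colon W=\pi_0\bW\to V$ with the following properties:
\begin{enumerate}
\item[(1)] $W$ is flat over $\Z$, and $\pi_*(X\otimes\bW)\cong\pi_*X\otimes_\Z W$ for every spectrum $X$;
\item[(2)] $\ker(\theta)$ is generated by a regular sequence $\xi$ of length at most one.
\end{enumerate}
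If $V/\fm$ has characteristic zero, take $\bW=HV$. If it has characteristic $p$, let $V^\flat$ be the tilt of $V$, which is a perfect $\mathbb{F}_p$-algebra. Take $\bW$ to be its ring of spherical Witt vectors \cite[Example 5.2.7]{Lur18}. This is flat over the sphere and has $\pi_0\bW=W(V^\flat)$. Fontaine's map $\theta\colon W(V^\flat)\to V$ is surjective, and its kernel is generated by a non-zero-divisor \cite[Section 3]{BMS18}. If $C$ itself has characteristic $p$, then $V^\flat=V$ and $\xi=p$.
\end{Rec}

\begin{Thm}\label{thm:realization}
In the situation of Notation~\ref{not:valuation}, there are
\begin{itemize}
\item a commutative $R_\fp$-algebra $R'$ with $\pi_*R'=B[u^{\pm1}]$, where $B=\pi_0R'$ and $|u|=2$,
\item a surjection $\psi\colon B\to V$ with $\psi(au^{-d})=\varphi(a)$ for all $a\in R_{2d}$, and
\item an $R'$-module $N$ with $\pi_*N\cong V[u^{\pm1}]$, on which $B$ acts through $\psi$.
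\end{itemize}
\end{Thm}

\begin{proof}
Let $\MUP$ be periodic complex bordism, and put $R'=R_\fp\otimes\MUP\otimes\bW$, the tensor products being taken over the sphere. As $R$ is even, it is complex orientable. Hence $\pi_*R'=B[u^{\pm1}]$ with
\[
B\cong\Lambda\otimes_\Z W,\qquad\Lambda=(R_*)_\fp[b_1,b_2,\dots].
\]
Here $\Lambda$ is regarded as ungraded, and $a\in R_{2d}$ corresponds to $au^{-d}$. Extend $\varphi$ to $\Lambda$ by $b_i\mapsto0$, and put $\psi=\varphi\otimes\theta$.

Choose $x_j$ and $s_i$ as in \eqref{eq:chart}, and lift each $s_i$ to a homogeneous element of $(R_*)_\fp$. Let $P$ be the polynomial ring over $\Z$ on variables $X_j$, $S_i$, and $b_i$, and map it to $\Lambda$ in the evident way. For each variable $t$ of $P$, choose $a_t\in W$ with $\theta(a_t)=\varphi(t)$, and put $y_t=t-a_t$. Choose also a nonzero $\varpi\in\fm$ and a lift $w\in W$ of it. Write $V_m=V/\varpi^m$.

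\emph{Step 1: the Koszul complex of the sequence $(\xi,w^m,(y_t)_t)$ over $B$ has homology $V_m$, concentrated in degree zero, and $B$ acts on it through $\psi$.}

In the polynomial ring $P\otimes_\Z W$ over $W$ this sequence is regular, with quotient $V_m$. Since $W$ is flat over $\Z$, its Koszul complex is a resolution of $V_m$ by flat $P$-modules. The Koszul complex over $B$ is obtained from it by base change along $P\to\Lambda$. It therefore computes $\Lambda\otimes^{\mathbb{L}}_PV_m$.

Give $X_j$ and $S_i$ the degrees of $x_j$ and $s_i$. Let $P'$ be the localization of $P$ at those homogeneous elements of $\Z[X,S]$ whose image lies outside $\fp(R_*)_\fp$. These elements are units in $\Lambda$ and in $V$, so we may replace $P$ by $P'$. The sequence $X$ is regular on both $P'$ and $\Lambda$, and $P'/(X)\to\Lambda/(x)$ is an isomorphism by \eqref{eq:chart}. So the cone $Q$ of $P'\to\Lambda$ satisfies
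\[
Q\otimes^{\mathbb{L}}_{P'}P'/(X)=0.
\]
The finitely many elements $\varphi(x_j)$ lie in $\fm$, and $V$ has rank one. Hence a power of the ideal $(X)$ annihilates $V_m$, so that $V_m$ has a finite filtration by $P'/(X)$-modules. It follows that $Q\otimes^{\mathbb{L}}_{P'}V_m=0$. In other words, $V_m\to\Lambda\otimes^{\mathbb{L}}_{P'}V_m$ is an equivalence. The map $\Lambda\otimes_{P'}V_m\to V_m$ induced by $\varphi$ is a left inverse of this isomorphism, hence its inverse. This identifies the action of $B$.

\emph{Step 2: the module $N$.}

Let $N_0$ be the tensor product over $R'$ of the cones of $\xi$ and of all $y_t$, formed as the colimit of its finite subproducts. The module $N_0/w^m$ has an exhaustive increasing filtration by the number of cone directions used. The $E^1$-page of its spectral sequence is the Koszul complex of Step~1, tensored with $\Z[u^{\pm1}]$. Therefore $\pi_*(N_0/w^m)\cong V_m[u^{\pm1}]$, generated by the bottom cell.

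The maps $N_0/w^{m+1}\to N_0/w^m$ preserve the bottom cell, so they induce the canonical surjections on homotopy groups. Put $N=\lim_mN_0/w^m$. Since $V$ is $\varpi$-adically complete, the Milnor sequence gives $\pi_*N\cong V[u^{\pm1}]$, with $B$ acting through $\psi$.
\end{proof}

\subsection{Finite generation}

We keep the notation of Theorem~\ref{thm:realization} and write $J=\ker(\psi)$. For every $k\geq1$ the ring $B/J^k$ is local, with maximal ideal $\psi^{-1}(\fm)/J^k$.

\begin{Lem}\label{lem:finite}
For $M\in\Perf(R)$ and $i\in\Z$, the $B$-module $\pi_i(M\otimes_RN)$ is finitely generated and is annihilated by a power of $J$.
\end{Lem}

\begin{proof}
Let $\mathcal{C}$ be the class of $B$-modules which have a finite filtration whose quotients are finitely presented $V$-modules. It is closed under extensions. We claim that if $X$ is a finitely presented $V$-module, $Y\in\mathcal{C}$, and $g\colon X\to Y$ is $B$-linear, then $\ker(g)$ is a finitely presented $V$-module and $\coker(g)\in\mathcal{C}$.

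We argue by induction on the length of the filtration. Let $Y'\subseteq Y$ be its penultimate term. The composite $X\to Y/Y'$ is $V$-linear because $\psi$ is surjective. As valuation rings are coherent, its kernel $X'$ and its cokernel are finitely presented over $V$. Now $\ker(g)=\ker(X'\to Y')$, and $\coker(g)$ is an extension of $\coker(X\to Y/Y')$ by $\coker(X'\to Y')$. The claim follows.

Suppose that $M$ is the cone of a map $\Sigma^jR\to M'$. Each homotopy group of $\Sigma^jN$ is $V$ or $0$. By the claim and the long exact sequence, if all $\pi_i(M'\otimes_RN)$ lie in $\mathcal{C}$, then so do all $\pi_i(M\otimes_RN)$. This proves the lemma for finite cell modules. Its conclusion passes to retracts.
\end{proof}

\begin{Prop}\label{prop:nakayama}
In the situation of Notation~\ref{not:valuation}, let $M\in\Perf(R)$. If $M\otimes K(\fp)=0$, then $M\otimes K(\fq)=0$.
\end{Prop}

\begin{proof}
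We first show that $M\otimes N=0$. Let $M'$ be perfect with $M'\otimes N\neq0$, and let $f\in\fp$ have degree $2d$. Then $\psi(fu^{-d})\in\fm$. By Lemma~\ref{lem:finite} and Nakayama's lemma over $B/J^k$, multiplication by $f$ is not surjective on $\pi_*(M'\otimes N)$. So $M'/f\otimes N\neq0$. By induction, $M\otimes N\neq0$ would imply $M\otimes\Kos(f_1,\dots,f_n)\otimes N\neq0$ for all homogeneous $f_1,\dots,f_n\in\fp$. As $N$ is an $R_\fp$-module, this contradicts Proposition~\ref{prop:dichotomy}(a).

Next, choose $w\in B$ with $\psi(w)$ a nonzero element of $\fm$, and put $N'=N[w^{-1}]$. Then $M\otimes N'=0$ and $\pi_*N'=C[u^{\pm1}]$. Homogeneous elements outside $\fq$ act invertibly on $\pi_*N'$, so $N'$ is an $R_\fq$-module.

Elements of $\fq$ act as zero on $\pi_*N'$. By induction on $n$, for homogeneous $g_1,\dots,g_n\in\fq$ the homotopy of $\Kos(g_1,\dots,g_n)\otimes N'$ is nonzero and every homogeneous element of $\fq$ acts nilpotently on it. In particular, $K_n(\fq)\otimes N'\neq0$ for all $n$. If $M\otimes K(\fq)$ were nonzero, Proposition~\ref{prop:dichotomy}(b) would exhibit one of these modules as a retract of $M\otimes\bD M\otimes K_n(\fq)\otimes N'=0$.
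\end{proof}

\subsection{The comparison map}

\begin{Thm}\label{thm:even}
If $R$ is residually polynomial, then $\rho\colon\Spc(\Perf(R))\to\Spec^h(R_*)$ is a homeomorphism.
\end{Thm}

\begin{proof}
The map $\rho$ is bijective by Corollary~\ref{cor:bijection}. Let $M$ be perfect, and put
\[
Z=\rho(\supp M)=\{\fp\mid M\otimes K(\fp)\neq0\}.
\]
By Lemma~\ref{lem:bijective}(a), the set $Z$ is constructible, and it suffices to show that it is closed under specialization. Suppose that $\fq_0\subseteq\fp_0$ with $\fq_0\in Z$ and $\fp_0\notin Z$.

Choose a valuation ring $V_0$ and a homomorphism of ungraded rings $\varphi_0\colon R_*\to V_0$ with kernel $\fq_0$, under which the maximal ideal contracts to $\fp_0$. For a prime $\fn$ of $V_0$, let $\fn^h$ be the homogeneous prime generated by the homogeneous elements of $\varphi_0^{-1}(\fn)$. Since $Z$ is constructible, there are homogeneous $g_1,\dots,g_l$ such that the condition $\fn^h\in Z$ depends only on the set $\{i\mid\varphi_0(g_i)\in\fn\}$.

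The primes of $V_0$ form a chain, and along it this set changes only finitely many times. Each change occurs between the adjacent primes
\[
\fn_-=\bigcap_ka^kV_0\qquad\text{and}\qquad\fn_+=\sqrt{aV_0},
\]
where $a=\varphi_0(g_i)$ is a nonzero non-unit. The condition $\fn^h\in Z$ holds for the zero ideal and fails for the maximal ideal. So for one such pair we have $\fn_-^h\in Z$ and $\fn_+^h\notin Z$.

The valuation ring $(V_0/\fn_-)_{\fn_+}$ has rank one. Extend its valuation to an algebraic closure of the fraction field and complete. This gives a homomorphism $\varphi\colon R_*\to V$ as in Notation~\ref{not:valuation}, with $\fq=\fn_-^h\in Z$ and $\fp=\fn_+^h\notin Z$. That contradicts Proposition~\ref{prop:nakayama}.
\end{proof}

\section{The Balmer spectrum for equivariant complex bordism}\label{sec:bordism}

In this section we prove Theorem~\ref{thmx:bordism}. We apply Theorem~\ref{thm:even} twice: to the geometric fixed points, which gives the points of the spectrum, and to the fixed points for a torus, which gives the topology.

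\subsection{Recollections on equivariant bordism}

\begin{Rec}\label{rec:bordism}
For a compact Lie group $G$, homotopical complex bordism $\MU_G$ is a commutative $G$-ring spectrum, and it restricts to $\MU_H$ on subgroups; see \cite{tD70} and \cite[Section 6.1]{Sch18}. We need the following facts for abelian $A$.
\begin{enumerate}
\item[(1)] Each character $\chi$ of $A$ has a Thom equivalence $\MU_A\otimes S^\chi\simeq\Sigma^2\MU_A$ of modules, and hence an Euler class $e_\chi\in\pi_{-2}^A\MU_A$. Euler classes are compatible with restriction, and the trivial character has Euler class zero.
\item[(2)] The ring $L_A=\pi_*^A\MU_A$ is concentrated in even degrees, by work of L\"offler and Comeza\~na \cite[Section 5]{Com96}.
\item[(3)] There are isomorphisms
\[
\pi_*\Phi^A\MU_A\cong L_A[e_\chi^{-1}\mid\chi\neq1]\cong\MU_*[e_\chi^{\pm1},z_{\chi,i}\mid\chi\neq1,\ i\geq1],
\]
with all generators in even degrees \cite{tD70,Sin01}.
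\end{enumerate}
Since $\MU_*$ is a polynomial ring over $\Z$, the ring spectrum $\Phi^A\MU_A$ is residually polynomial, with $r=0$ at every prime.
\end{Rec}

The next two lemmas are known in substance, see \cite{Sin01,Hau22,HM23}. We include the proofs because we need these precise forms. Let $T$ be a torus with character group $T^*$. For $B\subseteq T$, write $B^\perp\subseteq T^*$ for the group of characters that are trivial on $B$, and $R^B$ for the fixed point spectrum $(\MU_T)^B$. Thus $R^B$ is a commutative $R^T$-algebra with homotopy ring $L_B$.

\begin{Lem}\label{lem:euler}
Let $\chi_1,\dots,\chi_r$ be a basis of $B^\perp$. Then $e_{\chi_1},\dots,e_{\chi_r}$ is a regular sequence in $L_T$, and restriction identifies the quotient with $L_B$. Moreover, $R^B$ is a perfect $R^T$-module.
\end{Lem}

\begin{proof}
Put $T_j=\bigcap_{i\leq j}\ker(\chi_i)$, so that $T_0=T$ and $T_r=B$. The characters are linearly independent, so $\chi_{j+1}$ maps $T_j$ onto the circle. Its unit sphere is therefore the $T_j$-orbit $T_j/T_{j+1}$. Mapping the cofiber sequence $S(\chi_{j+1})_+\to S^0\to S^{\chi_{j+1}}$ into $\MU_{T_j}$ gives a cofiber sequence of $R^T$-modules
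\[
\Sigma^{-2}R^{T_j}\xrightarrow{\ e_{\chi_{j+1}}\ }R^{T_j}\longrightarrow R^{T_{j+1}}.
\]
All three terms are even, so the homotopy groups form a short exact sequence. Both assertions follow by induction on $j$.
\end{proof}

\begin{Lem}\label{lem:strata}
For every $A\subseteq T$, the geometric fixed point homomorphisms induce a bijection
\[
\bigsqcup_{B\subseteq A}\Spec^h(\pi_*\Phi^B\MU_B)\xrightarrow{\ \sim\ }\Spec^h(L_A).
\]
Moreover, $R^T$ is residually polynomial.
\end{Lem}

\begin{proof}
We first show that $e_{\chi\lambda^{-1}}\in(e_\chi,e_\lambda)$ for all $\chi,\lambda\in T^*$. For the last two coordinate characters of $T\times S^1\times S^1$ this follows from Lemma~\ref{lem:euler}, applied to the subgroup $T\times1\times1$. The general case is obtained by restricting along the embedding $(\mathrm{id},\chi,\lambda)$.

Hence, for $\fp\in\Spec^h(L_T)$, the set $\{\chi\mid e_\chi\in\fp\}$ is a subgroup of $T^*$. It equals $B^\perp$ for a unique subgroup $B$. Every character of $B$ extends to $T$. By Lemma~\ref{lem:euler} and Recollection~\ref{rec:bordism}(3), the primes which give rise to a fixed $B$ are therefore exactly the homogeneous primes of
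\[
\bigl(L_T/(e_\chi\mid\chi\in B^\perp)\bigr)[e_\chi^{-1}\mid\chi\notin B^\perp]\cong\pi_*\Phi^B\MU_B.
\]
Such a prime contains the kernel of the surjection $L_T\to L_A$ if and only if $A^\perp\subseteq B^\perp$, that is, $B\subseteq A$. This gives the bijection.

Finally, the Euler classes of a basis of $B^\perp$ form a regular sequence in $(L_T)_\fp$. The quotient is a homogeneous localization of $\pi_*\Phi^B\MU_B$, which has the form required in \eqref{eq:chart}.
\end{proof}

\subsection{The spectrum of $\MU_A$}

Let $A$ be an abelian compact Lie group, and choose an embedding of $A$ in a torus $T$. The category $\Mod_A(\MU_A)$ is rigidly-compactly generated by the modules $\MU_A\otimes A/B_+$.

\begin{Prop}\label{prop:equivariantbijection}
The comparison map $\rho_A\colon\Spc(\Perf_A(\MU_A))\to\Spec^h(L_A)$ is bijective. The prime ideals of $\Perf_A(\MU_A)$ are the pairwise distinct ideals
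\[
\{M\mid\Phi^BM\otimes_{\Phi^B\MU_B}K(\fp)=0\},\qquad B\subseteq A,\quad\fp\in\Spec^h(\pi_*\Phi^B\MU_B).
\]
\end{Prop}

\begin{proof}
Naturality of the comparison map gives a commutative square
\[
\begin{tikzcd}
\bigsqcup_{B\subseteq A}\Spc(\Perf(\Phi^B\MU_B))\arrow[r]\arrow[d]&\Spc(\Perf_A(\MU_A))\arrow[d,"\rho_A"]\\
\bigsqcup_{B\subseteq A}\Spec^h(\pi_*\Phi^B\MU_B)\arrow[r]&\Spec^h(L_A).
\end{tikzcd}
\]
The left map is bijective by Corollary~\ref{cor:bijection}, and the bottom map is bijective by Lemma~\ref{lem:strata}. The functors $\Phi^B$ are symmetric monoidal, preserve coproducts, and are jointly conservative. So the top map is surjective by Recollection~\ref{rec:surjective}. It follows that all four maps are bijective, and Corollary~\ref{cor:bijection} describes the primes.
\end{proof}

\begin{Thm}\label{thm:main}
For every abelian compact Lie group $A$, the map $\rho_A$ is a homeomorphism.
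\end{Thm}

\begin{proof}
Let $M\in\Perf_A(\MU_A)$. It suffices to show that $\rho_A(\supp M)$ is closed. We compare it with the support of the $R^T$-module
\[
E=(M\otimes\bD M)^A.
\]
This module is perfect. Indeed, the duals of the modules $\MU_A\otimes A/B_+$ generate $\Perf_A(\MU_A)$ as a thick subcategory. Their fixed points are the spectra $R^B$, which are perfect over $R^T$ by Lemma~\ref{lem:euler}.

By Lemma~\ref{lem:strata} and Theorem~\ref{thm:even}, the comparison map $\rho$ of $R^T$ is a homeomorphism. In particular, $\rho(\supp E)$ is closed in $\Spec^h(L_T)$. We claim that $\rho_A(\supp M)$ is its preimage under the continuous map $\Spec^h(L_A)\to\Spec^h(L_T)$.

Let $\fp\in\Spec^h(L_A)$ have image $\tilde\fp$. Since $L_T\to L_A$ is surjective, all homogeneous elements of $L_A$ lift to $L_T$. For a finite sequence $f$ of homogeneous elements of $L_T$, with image $\bar f$ in $L_A$, exactness of fixed points gives
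\begin{equation}\label{eq:koszulfixed}
E\otimes_{R^T}\Kos(f)\simeq(M\otimes\bD M\otimes\Kos(\bar f))^A.
\end{equation}
We apply Lemma~\ref{lem:bijective}(b) in both categories.

Suppose that $\fp\notin\rho_A(\supp M)$. Then there are $f$ in $\tilde\fp$ and $\sigma\notin\tilde\fp$ such that $\sigma$ acts as zero on $M\otimes\Kos(\bar f)$. By \eqref{eq:koszulfixed}, the perfect module $E\otimes\Kos(f)$ vanishes after inverting $\sigma$, so a power of $\sigma$ acts as zero on it. Hence $\tilde\fp\notin\rho(\supp E)$.

Conversely, suppose that $\sigma\notin\tilde\fp$ acts as zero on $E\otimes\Kos(f)$, with $f$ in $\tilde\fp$. Then it acts as zero on $E\otimes\Kos(f)\otimes\bD\Kos(f)$. The dual of a Koszul object is a shift of itself. By \eqref{eq:koszulfixed}, the homotopy groups of this module are thus the graded endomorphisms of $M\otimes\Kos(\bar f)$. So $\sigma$ annihilates the identity of $M\otimes\Kos(\bar f)$, and $\fp\notin\rho_A(\supp M)$.
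\end{proof}

\begin{Cor}\label{cor:classification}
For $M\in\Perf_A(\MU_A)$, let $I(M)\subseteq L_A$ be the annihilator of the identity map of $M$.
\begin{enumerate}
\item[(a)] We have $\rho_A(\supp M)=V(I(M))$, and $I(M)$ has the same radical as an ideal generated by a finite sequence $f$ of homogeneous elements. The modules $M$ and $\Kos(f)$ generate the same thick $\otimes$-ideal.
\item[(b)] The assignment $\mathcal{J}\mapsto\bigcup_{M\in\mathcal{J}}V(I(M))$ is a bijection from the thick $\otimes$-ideals of $\Perf_A(\MU_A)$ to the Thomason subsets of $\Spec^h(L_A)$.
\end{enumerate}
\end{Cor}

\begin{proof}
By Theorem~\ref{thm:main}, the set $\rho_A(\supp M)$ is closed and has quasi-compact complement. It is therefore $V(f)=\rho_A(\supp\Kos(f))$ for a finite sequence $f$. A homogeneous element $\sigma$ vanishes on $V(f)$ if and only if $M$ lies in the thick $\otimes$-ideal generated by $\unit/\sigma$. This happens if and only if $\sigma$ acts nilpotently on $M$. Hence $V(f)=V(I(M))$. The remaining statements follow from Recollection~\ref{rec:balmer}.
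\end{proof}

\section{Further results and examples}\label{sec:further}

We close with what the method gives for nonabelian groups, and with two examples which mark the limits of our results.

\subsection{Nonabelian finite groups}

\begin{Cor}\label{cor:nonabelian}
For every finite group $G$, there is a decomposition into locally closed subspaces
\[
\Spc(\Perf_G(\MU_G))=\bigsqcup_{(H)}\Spec^h(\pi_*\Phi^H\MU_H)/W_G(H),
\]
indexed by the conjugacy classes of subgroups, where $W_G(H)=N_G(H)/H$.
\end{Cor}

\begin{proof}
For any commutative $G$-ring spectrum $R$, the space $\Spc(\Perf_G(R))$ decomposes into locally closed subspaces $\Spc(\Perf(\Phi^HR))/W_G(H)$, by \cite[Theorem 4.3]{BCHNP}. The description of $\pi_*\Phi^H\MU_H$ as a Laurent polynomial ring in Recollection~\ref{rec:bordism}(3) holds for every finite $H$, with $\chi$ ranging over the nontrivial irreducible representations \cite{tD70}. So Theorem~\ref{thm:even} applies to $\Phi^H\MU_H$.
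\end{proof}

Our proof of Theorem~\ref{thm:main} does not extend to this case. It relies on Lemma~\ref{lem:euler} to lift the polynomial generators of each stratum, whereas for nonabelian $G$ the Weyl groups may permute those generators.

\subsection{Two examples}

\begin{Exa}\label{ex:quasiaffine}
Theorem~\ref{thm:even} fails for general even ring spectra. Let $U=\mathbb{A}^3_\Q\setminus\{0\}$ and $R=R\Gamma(U,\mathcal{O}_U)$. The homotopy ring of $R$ consists of $\Q[x,y,z]$ in degree $0$ and the square-zero ideal $H^2(U,\mathcal{O}_U)$ in degree $-2$. So $R$ is even and $\Spec^h(R_*)=\mathbb{A}^3_\Q$. But $\Kos(x,y,z)=0$, because the Koszul complex is exact on $U$. The origin is therefore not in the image of $\rho$.
\end{Exa}

\begin{Exa}\label{ex:localizing}
The residue fields do not detect all modules, even for the trivial group. Write $\MU_*=\Z[x_1,x_2,\dots]$, and let $I$ be the Brown--Comenetz dual of $\MU$. Its homotopy groups are torsion and bounded above. So $I_\fp=0$ unless $\fp=(p,x_1,x_2,\dots)$ for a prime number $p$.

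In that case, use the sequence $f=(p,x_1,x_2,\dots)$ in Construction~\ref{con:fields}. By induction, $\pi_*(I\otimes K_n(\fp))$ is a shift of the graded Pontryagin dual of $(\MU_*)_{(p)}/(f_1,\dots,f_n)$ for $n\geq1$, and $f_{n+1}$ acts surjectively on it. The transition maps thus vanish on homotopy groups. Hence $I\otimes K(\fp)=0$ for all $\fp$, although $I\neq0$.
\end{Exa}

\end{document}
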